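# Multiscale proof of a critical phase in 2D five-state clock models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical phase of two-dimensional $q$-state clock models is studied by rigorous methods. A weak $q$-fold anisotropy is proved to preserve the algebraic decay of the XY model whenever the helicity modulus is below the universal value $q^2T/8\pi$. Together with the recently obtained critical stiffness of the XY model, this yields a critical phase for every $q\ge5$. The result is extended to discrete spins: a five-state clock ferromagnet with periodic finite-range couplings has a critical phase, with decay exponents arbitrarily close to $1/4$ on an interval of temperatures. In this family of models the threshold $q=5$ is sharp. Finally, the nearest-neighbour clock model is shown to have two distinct transitions for every $q\ge11$.

## 1. Introduction

The two-dimensional XY model has no ordered phase, but its correlations decay algebraically below the Berezinskii-Kosterlitz-Thouless (BKT) temperature [1]. Order becomes possible when the symmetry is reduced to $\mathbb Z_q$. This happens in the clock model
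$$H=-\sum_{(i,j)}J_{ij}\cos(\theta_i-\theta_j),\qquad \theta_i\in\tfrac{2\pi}q\mathbb Z_q,\quad J_{ij}\ge0,\tag1$$
and in its version with continuous angles and nearest-neighbour couplings,
$$H=-\sum_{(i,j)}\cos(\theta_i-\theta_j)-h\sum_i\cos q\theta_i .\tag2$$
Treating $h$ as a perturbation, José *et al.* [2] predicted a critical phase between the two temperatures at which the helicity modulus equals $2T/\pi$ and $q^2T/8\pi$. This interval is non-empty only for $q\ge5$.

The borderline case $q=5$ has mainly been studied numerically, with nearest-neighbour couplings. After Monte Carlo simulations [3,4], Chatelain [5] computed the helicity modulus by DMRG and found agreement with two BKT transitions and with both universal values. Tensor-network calculations later located the transitions near $T=0.906$ and $0.952$ [6]. Since BKT correlation lengths are extremely large, such data cannot prove that the correlation length is infinite on a whole interval.

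Much less has been proved. Fröhlich and Spencer obtained the critical phase for sufficiently large $q$, without an explicit threshold [7]. For the Villain interaction, the comparison argument of [8] and the bound of [9] lead to $q\ge14$. Cardy used duality to exhibit massless behaviour in a more general two-parameter $\mathbb Z_5$ model [10]. Weak periodic potentials are controlled up to the sharp threshold for a Gaussian field, which has no vortices [11]. Recently, the critical stiffness and the exponent $1/4$ of the isotropic XY model were derived in the preprint [12]. To our knowledge, no critical phase has been established for $q=5$, either in (2) with $h>0$ or in (1) with periodic finite-range couplings.

In this paper, the critical phase is established on the square lattice in three cases:

- model (2), for every $q\ge5$ and small $h$ (Theorem 1);
- model (1) with suitable finite-range couplings, for every $q\ge5$ (Theorem 2);
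- model (1) with nearest-neighbour couplings, for every $q\ge11$ (Theorem 3).

The first two use the result of [12], and the third does not. The nearest-neighbour model with $5\le q\le10$, which includes the models simulated in [5], remains open. The second section presents an algorithm that removes the anisotropy scale by scale. The three theorems are proved in the third section, before the conclusions.

## 2. Observables, multiscale algorithm and convergence

The correlation function $G(x)$ is the limit of $\langle\cos(\theta_0-\theta_x)\rangle$ in growing boxes with free boundaries, at inverse temperature $\beta=1/T$. A *critical phase* is an interval of $\beta$ on which $G$ tends to zero, but not exponentially fast.

Ginibre's inequalities [13] are used repeatedly. For a weight $\exp\sum_mJ_m\cos(m\cdot\theta)$ with integer vectors $m$ and $J_m\ge0$, the averages $\langle\cos m\cdot\theta\rangle$ are non-negative and increase with each $J_m$. This follows from
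$$\iint\prod_j(\cos m_j\cdot\theta\pm\cos m_j\cdot\theta')\,d\theta\,d\theta'\ge0.\tag3$$
Angular integrals are always normalized. In particular, $G$ is bounded below by the XY correlation with the same couplings, and above by the limit inferior of the correlation on large tori.

The helicity modulus of the XY model is measured on a *cell* $\{0,\dots,L\}^2$. For a real function $\tau$ on its oriented edges, let
$$Z(\tau)=\int\exp\Big({\sum_e}'J_e\cos(\nabla_e\theta+\tau_e)\Big)d\theta .$$
Here $\theta=0$ on the perimeter, and the prime gives a factor $1/2$ to perimeter edges. Arbitrary boundary angles can be absorbed into $\tau$. For $J_e=\beta$ and a uniform twist $\tau_e=t\cdot e$, $t\in\mathbb R^2$, define $\kappa_L$ by
$$\ln\frac{Z(\tau)}{Z(0)}=-\tfrac12\kappa_L(\beta)L^2|t|^2+O(|t|^4).$$
Thus $\kappa_L$ is $\beta$ times the helicity modulus of the cell. It is continuous in $\beta$.

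Two results on the nearest-neighbour XY model are taken from the literature.

**(I)** [14, Theorem 1] There is $\beta_c\in(0,\infty)$ such that $G_{XY}$ decays exponentially for $\beta<\beta_c$, while $G_{XY}(x)\ge c/|x|$ for $\beta\ge\beta_c$.

**(II)** [12, main theorem and Sections 2 and 6] At $\beta_c$, $G_{XY}(re_1)=r^{-1/4+o(1)}$. Moreover, consider heights in $2\pi\mathbb Z$ on a free $L\times L$ square, with the Bessel weight $I_j(\beta)$ for a step $2\pi j$. Let $a_L(\beta)$ be the variance of $L^{-1}$ times the sum of all horizontal steps. Then $a_L(\beta_c)\to8\pi$.

The Fourier expansion of $Z$ produces exactly these heights on the faces of the cell. It gives $\kappa_L=a_L/4\pi^2+\beta/L$, where the last term comes from the perimeter. Therefore
$$\lim_{L\to\infty}\kappa_L(\beta_c)=2/\pi.\tag4$$

We first show that no boundary condition makes a cell stiffer than the uniform one.

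**Lemma 1.** *Let $K'>\kappa_L(\beta)$. There is $\delta>0$ with the following property. If $|J_e-\beta|\le\delta$, $|t|\le g\le\delta$ and $|A_e-t\cdot e|\le\delta g$ for all $e$, then for all $\tau$*
$$|Z(\tau+iA)|\le e^{K'L^2g^2/2}Z(\tau),\qquad Z(\tau+A)Z(\tau-A)\ge e^{-K'L^2g^2}Z(\tau)^2.\tag5$$

*Proof.* The substitution $\theta=u+v$, $\theta'=u-v$ preserves the uniform measure and gives
$$Z(\tau+A)Z(\tau-A)=\iint\exp\Big(2{\sum_e}'J_e\cos(\nabla_eu+\tau_e)\cos(\nabla_ev+A_e)\Big)du\,dv .$$
Expanding the exponential shows that this is a positive semi-definite kernel in $(\tau,A)$. The Cauchy-Schwarz inequality at the arguments $(\tau\pm A)/2$ reads
$$Z(\tau)^2Z(A)^2\le Z(\tau+A)Z(\tau-A)Z(0)^2.\tag6$$
This is the cosine analogue of an inequality of Regev and Stephens-Davidowitz [15]. At second order in $A$, it gives
$$-\partial_A^2\ln Z(\tau)\le-\partial_A^2\ln Z(0)\le(\kappa_L+O(\delta))L^2g^2 .$$
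By compactness, $\ln Z$ is analytic and bounded in a fixed complex neighbourhood of the real $\tau$. Taylor's formula, with a uniform remainder $O(g^3)$, yields (5). ∎

The anisotropy will be represented by rare defects. A *defect* is a bounded function $F\ge0$ of the angles in a finite set, its support, which is invariant under a global rotation by $2\pi/q$. It is *neutral* if it is invariant under all global rotations. An observable has *unit charge* if its modulus is at most 1 and the rotation by $2\pi/q$ multiplies it by $e^{2\pi i/q}$. We work on a large torus whose side $M$ is a multiple of $2L$, tiled by cells. The Euclidean ball is denoted $B(z,r)$.

**Proposition.** *Suppose that*
$$\kappa_L(\beta)<K<\frac{q^2}{8\pi},\qquad 0<\eta\le\frac1{2\pi K},\qquad\eta<\frac{q^2}{4\pi K}-2.\tag7$$
*There are $\delta,p_0,C>0$ with the following property. Assume that, given an auxiliary random variable $\xi$, the angles have a density proportional to*
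$$X(\theta)\prod_{y\in P_0}F_y(\theta),\qquad X=\exp\sum_eJ_e\cos\nabla_e\theta,\qquad|J_e-\beta|\le\delta,$$
*where $F_y$ is a defect supported on $y$ and its neighbours. The couplings, the defects and the set $P_0$ of marked sites may depend on $\xi$. Assume that any $m$ given sites are all marked with probability at most $p_0^m$. Then, for $M\ge10|x|$,*
$$|\langle O_0O_x^*\rangle|\le C|x|^{-\eta}$$
*for all observables $O_0(\theta_0,\xi)$ and $O_x(\theta_x,\xi)$ of unit charge.*

The proof occupies the rest of this section. It combines the complex translations of McBryan and Spencer [16], a positive expansion into neutral terms in the spirit of [7], and a decomposition of a sparse set into islands as in [17]. Decay bounds in terms of the renormalized stiffness appear in [12] for the pure model. The task here is to make them survive defects on all scales.

**Scales.** Put $d_m=m^2/4\pi K$. Choose $\gamma$ with $2+\eta<\gamma<d_q$, and then $\epsilon>0$ such that
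$$(2+\eta)(1+\epsilon)<\gamma,\qquad 2+(2+\gamma)\epsilon<\gamma.\tag8$$
For a large $r_0$, define
$$r_{k+1}=r_k^{1+\epsilon},\qquad\delta_k=1/\ln r_k,\qquad D_k=r_{k+1}/3,\qquad R_k=\delta_kD_k/16,$$
and take $p_0=r_0^{-\gamma}$. Then $r_k\ll R_k\ll D_k$ and $\sum_k\delta_k=o(1)$. In this section, $o(1)$ refers to $r_0\to\infty$.

After $k$ steps of the algorithm, the weight will be $X$ times a product of defects of two kinds:

- *active* defects, each attached to a site $y$ of a set $P_k\subset P_0$ and supported in $B(y,r_k)$;
- *neutral* defects, each supported in a ball $B(z,2R_j)$ with $j<k$ and $z\in\mathcal C_j$. Here $\mathcal C_j\subset P_j$ is a set whose points are more than $D_j$ apart.

The next lemma states that the neutral defects do not spoil the spin-wave estimate. A bar denotes the average over global rotations, and $\hat F_p(\theta)=\int F(\theta+\alpha)e^{-ip\alpha}d\alpha$.

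**Lemma 2.** *Let $o$ be a site, $s\ge r_0$ and $S\ge18s$. Suppose that*
$$\text{for each }j<k,\quad D_j\le s\quad\text{or}\quad\operatorname{dist}(o,\mathcal C_j)\ge D_j.\tag9$$
*Let $W$ be the product of the edge factors and neutral defects that meet $B(o,S)$. Let $m\in\{1,q\}$, and let $F$ be bounded and supported in $B(o,s)$, with $\hat F_p=0$ for $0<|p|<m$. If $r_0$ is large, then*
$$\Big|\int W(F-\overline F)\Big|\le C_1(s/S)^{d_m}\int W\,\overline{|F|}.\tag{10}$$
*The integrals run over the angles in $B(o,S)$, the other angles are arbitrary, and $C_1$ depends only on $K$ and $q$.*

*Proof.* We first collapse the neutral defects to points. Let $\varphi_j$ be the identity outside the disjoint balls $B(z,D_j/2)$, $z\in\mathcal C_j$. In each ball it acts radially, sending the radii $[0,4R_j]$ to $0$ and $[4R_j,D_j/2]$ linearly onto $[0,D_j/2]$. It is $(1+\delta_j)$-Lipschitz and moves points by at most $4R_j=\delta_jD_j/4$.

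The map $\Psi=\varphi_{k-1}\circ\dots\circ\varphi_0$ is therefore $(1+o(1))$-Lipschitz. It is constant on each $B(z,3R_j)$, $z\in\mathcal C_j$, because $\sum_{i<j}4R_i\le R_j$. By (9), $\varphi_j$ moves $y$ by at most $\delta_j\max(|y-o|,s)$. Hence $\Psi$ changes $\max(|y-o|,s)$ only by a factor $1+o(1)$.

Let $u$ be the function
$$y\mapsto\max\Big(0,\ \ln\frac{S/3}{\max(|\Psi(y)-o|,3s)}\Big),$$
convolved with a smooth probability density of radius $\sqrt{r_0}$. It equals $\ln(S/9s)$ on $B(o,s+2L)$, vanishes outside $B(o,S-2L)$, and is constant within distance $2L$ of each neutral defect. Moreover
$$|\nabla u(y)|\le\frac{1+o(1)}{|y-o|},\qquad|\nabla^2u(y)|\le\frac{o(1)}{|y-o|}.$$

For real $\omega$, the change of variables $\theta\to\theta+\omega u$ leaves the neutral defects unchanged and multiplies $\hat F_p$ by $e^{ip\omega u(o)}$. The resulting expression for $\int W\hat F_p$ is entire in $\omega$, and thus constant. Take $\omega=ic\,\mathrm{sgn}(p)$ with $c=m/2\pi K$.

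A cell $Q$ on which $u$ is not constant meets neither a defect nor the support of $F$. Integrate over the interior of each such cell and apply Lemma 1, with $\kappa_L<K'<K$ and $g=c(1+o(1))/\operatorname{dist}(o,Q)$. The sum of $K'L^2g^2/2$ over these cells is at most $\pi Kc^2\ln(S/s)=d_m\ln(S/s)$. Since $|\hat F_p|\le\overline{|F|}$,
$$\Big|\int W\hat F_p\Big|\le(S/s)^{d_m}(S/9s)^{-c|p|}\int W\,\overline{|F|}.$$
These integrals are the Fourier coefficients of $\alpha\mapsto\int W(\theta)F(\theta+\alpha)$. That function is continuous, as the change of variables $\theta\to\theta-\alpha u/u(o)$ shows. Summing over $|p|\ge m$ and using $cm=2d_m$ gives (10). ∎

**One step of the algorithm.** A site $z\in P_k$ is *isolated* if no $y\in P_k$ satisfies $r_k<|y-z|\le D_k$. Its *island* is $P_k\cap B(z,r_k)$. Two isolated sites either have the same island or are more than $D_k$ apart. Choose one isolated site in each island; these sites form $\mathcal C_k$.

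For $z\in\mathcal C_k$, let $F$ be the product of the active defects of its island. It is supported in $B(z,2r_k)$, and no other active defect meets $B(z,R_k)$. Apply Lemma 2 with $o=z$, $s=2r_k$, $S=R_k$ and $m=q$. The functions $\Phi=\int WF$ and $\Phi_0=\int W\overline F$ of the remaining angles satisfy
$$|\Phi-\Phi_0|\le v_k\Phi_0,\qquad v_k=C_1(2r_k/R_k)^{d_q}.$$
Since $\Phi_0$ is neutral, this gives the decomposition
$$\Phi=(1-v_k)\Phi_0+\Phi_1,\qquad0\le\Phi_1\le2v_k\Phi.\tag{11}$$

Divide each of the two terms by the product of the edge factors in $W$. Each then becomes a defect supported in $B(z,2R_k)$, which replaces the defects contained in $WF$. In the first term the new defect is neutral, and the island is erased from the marked set. In the second it is active and attached to $z$, and the island *survives*.

The balls $B(z,2R_k)$ are disjoint, so all islands can be treated at once. The weight is replaced by a sum of non-negative weights with the same total integral. One of them is drawn with probability proportional to its integral, and this defines $P_{k+1}$. By (11), any $m$ given islands all survive with conditional probability at most $(2v_k)^m$.

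**Convergence.** We claim that, for sites $y_1,\dots,y_m$ more than $r_k$ apart,
$$\mathbb P(y_1,\dots,y_m\in P_k)\le r_k^{-\gamma m}.\tag{12}$$
This holds for $k=0$. Take now sites more than $r_{k+1}$ apart. If $y_i\in P_{k+1}$, then $y_i\in P_k$, and either it is isolated and its island survives, or it has a partner $y_i'\in P_k$ with $r_k<|y_i'-y_i|\le D_k$. The islands involved are distinct, and all the sites and partners are more than $r_k$ apart. The probability is thus at most
$$\big(2v_kr_k^{-\gamma}+r_{k+1}^2r_k^{-2\gamma}\big)^m .$$
We have $v_k=O((r_k^{-\epsilon}\ln r_k)^{d_q})$ and $d_q>\gamma$. With (8), the bracket is therefore at most $r_{k+1}^{-\gamma}$ for large $r_0$. This proves (12), and it is here that $K<q^2/8\pi$ is needed.

**End of the proof.** We may assume $|x|\ge54r_0$. Perform $n$ steps, where $r_n\le|x|/54<r_{n+1}$. Whenever an integrated ball meets the support of one of the two observables, replace that observable by its conditional average given the angles outside the ball. No ball meets both supports, so $\langle O_0O_x^*\rangle$ is preserved. After $k$ steps, the observables still have unit charge and are supported in $B(0,r_k)$ and $B(x,r_k)$.

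Let $j\le n$ be the smallest index such that, for all $j\le i<n$, the set $P_i$ has no site within $D_i$ of $0$ or $x$. The final supports have radius at most $r_j$, and (9) holds at $0$ and at $x$ with $s=r_j$. By (12), $\mathbb P(j=i+1)\le Cr_{i+1}^2r_i^{-\gamma}$.

Outside an event of probability $C|x|^2r_n^{-\gamma}$, the set $P_n$ avoids $B(0,2|x|)$. The balls of radius $|x|/3$ around $0$ and $x$ then meet no active defect, and they are independent given the other angles. An observable of unit charge has $\overline O=0$. Lemma 2 with $m=1$ thus bounds the average of the product by $C(r_j/|x|)^{2d_1}$. Since $\eta\le2d_1$,
$$|\langle O_0O_x^*\rangle|\le C|x|^{-\eta}\Big(r_0^\eta+\sum_{i\ge0}r_{i+1}^{2+\eta}r_i^{-\gamma}\Big)+C|x|^2r_n^{-\gamma}.$$
By (8), the series converges and the last term is $O(|x|^{-\eta})$. ∎

## 3. Existence of the critical phase

### 3.1. Helicity modulus and weak anisotropy

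Let $\mathcal Z(\Delta)$ be the partition function of (2) on the torus with a twist $\Delta=2\pi/q$ in one direction. As in [4,5], the helicity modulus of the anisotropic model is defined with this finite twist:
$$\beta\Upsilon_2=\frac2{\Delta^2}\ln\frac{\mathcal Z(0)}{\mathcal Z(\Delta)}.$$
It diverges with $M$ if domain walls have a positive tension.

**Theorem 1.** *Under (7), there is $h_0>0$ such that model (2) with $0\le h\le h_0$ satisfies*
$$G(x)\le C|x|^{-\eta},\qquad\limsup_{M\to\infty}\beta\Upsilon_2\le K<\frac{q^2}{8\pi}.$$
*In particular, for every $q\ge5$ and $0<\eta<1/4$ there are $\beta_*>\beta_c$ and $h_0>0$ such that*
$$c|x|^{-1}\le G(x)\le C|x|^{-\eta}\qquad\text{for all }\beta\in[\beta_c,\beta_*],\ 0\le h\le h_0 .$$

*Proof.* Write $e^{\beta h\cos q\theta_y}=e^{-\beta h}(1+F_y)$ and expand the product over $y$. Given the angles, the sites where $F_y$ is selected are independent and have probability at most $1-e^{-2\beta h}$. The Proposition gives the bound on $G$.

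For $\Upsilon_2$, perform $n$ steps, where $r_n\le M/10<r_{n+1}$. By (12) and (8), $P_n$ is empty with probability tending to 1. All operations are local and $\mathbb Z_q$-invariant, so they also expand $\mathcal Z(\pm\Delta)$ into non-negative terms with the same defects.

Consider a term with $P_n=\emptyset$, and let $\mathcal Z'(0)$ and $\mathcal Z'(\pm\Delta)$ be its values. Lift $\Psi$ to the plane, and let $u$ be its coordinate along the twist, multiplied by $\Delta/M$ and smoothed as in Lemma 2. All defects are neutral and $u$ is constant near each of them. A change of variables therefore turns the twist into the edge field $\pm\nabla u$, whose size exceeds $\Delta/M$ by a factor close to 1 for large $r_0$. The Cauchy-Schwarz inequality and the second bound in (5) give
$$\tfrac12\big[\mathcal Z'(\Delta)+\mathcal Z'(-\Delta)\big]\ge\sqrt{\mathcal Z'(\Delta)\mathcal Z'(-\Delta)}\ge e^{-K\Delta^2/2}\mathcal Z'(0).$$
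Summing over these terms and using $\mathcal Z(\Delta)=\mathcal Z(-\Delta)$ proves the bound on $\Upsilon_2$.

For $q\ge5$ and $\eta<1/4$, equation (4) shows that (7) holds at $\beta_c$, with $K$ close to $2/\pi$ and $L$ large. By continuity of $\kappa_L$, it also holds at some $\beta_*>\beta_c$. Ginibre's inequalities extend the upper bound to $\beta\le\beta_*$, and together with (I) they give the lower bound. ∎

### 3.2. Correlation function of discrete spins

Divide the square lattice into blocks of $N=n\times n$ sites. In (1), let $J_{ij}=J_0$ within a block, $J_{ij}=J_1$ between blocks that share a side, and $J_{ij}=0$ otherwise. Let $G_r$ be the correlation of two spins lying $r$ blocks apart along an axis.

**Theorem 2.** *For every $q\ge5$ and $0<\zeta<1/4$ there are $n$, couplings $J_0,J_1>0$ and $\beta_1<1$ such that*
$$c\,r^{-1/4-\zeta}\le G_r\le C\,r^{-1/4+\zeta}\qquad\text{for all }r\ge1,\ \beta\in[\beta_1,1].$$

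This model is paramagnetic at high temperature and, by the Peierls argument, ordered at low temperature. It therefore has at least two transitions. The condition $q\ge5$ cannot be improved. For $q=2,3$ the model is a Potts ferromagnet on a transitive graph, and for $q=4$ it is a pair of Ising ferromagnets. Their transitions are sharp [18], whatever $n$, $J_0$ and $J_1$.

*Proof.* The blocks are tuned close to their mean-field critical point, as in the construction of Simon and Griffiths [19]. Fix $b>\beta_c$ such that (7) holds at inverse temperature $b$ with $\eta=1/4-\zeta$. Put
$$\mu=N^{-2/9},\quad\lambda=N^{1/9},\quad\Gamma=\frac{N\mu^2}2-\frac\lambda{16},\quad J_0=\frac{\mu^2}\Gamma,\quad J_1=\frac{b\mu^2}{\Gamma^2}.$$
The purpose of this choice is that $N\mu^4=\lambda$ diverges while $N\mu^5=1/\lambda$ vanishes. Let $w_x\in\mathbb R^2$ be $\mu/\Gamma$ times the sum of the spins of block $x$. At $\beta=1$, the Boltzmann weight is proportional to
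$$\exp\Big(\frac\Gamma2\sum_x|w_x|^2+b\sum_{(x,y)}w_x\cdot w_y\Big).\tag{13}$$

*A single block.* Let $z(v)$ be the average of $e^{v\cdot\sigma}$ over the $q$ unit vectors $\sigma$. Define the probability measure
$$\nu\propto e^{-V(\psi)}d^2\psi,\qquad V(\psi)=\tfrac12\Gamma|\psi|^2-N\ln z(\mu\psi).$$
For $q\ge5$, the moments of $\sigma$ up to order four are those of the uniform law on the circle. Hence $\ln z(v)=|v|^2/4-|v|^4/64+O(|v|^5)$, and on bounded sets
$$V(\psi)=\frac\lambda{64}\big[(|\psi|^2-1)^2-1\big]+O(1/\lambda).\tag{14}$$

To control large $\psi$, put $t=|v|$. Bounding all higher moments by the fourth one gives
$$z(v)\le1+\frac{t^2}4+\frac{t^4}{64}+\frac38\sum_{k\ge5}\frac{t^k}{k!}\le e^{t^2/4}-\frac{t^4}{80}.$$
The last step is a termwise comparison after using $2t^{2j+1}\le t^{2j}+t^{2j+2}$. Since also $\ln z\le t$, we get $\ln z\le t^2/4-c\min(t^4,t^2)$. Thus $V\ge\lambda|\psi|^2$ outside a fixed disc when $N$ is large. For any fixed $\delta'>0$, it follows that
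$$\int_{||\psi|-1|>\delta'}e^{2b|\psi|^2}d\nu\longrightarrow0\qquad(N\to\infty).\tag{15}$$
The same statements hold for continuous spins.

*Upper bound.* On the torus of blocks, consider the joint weight
$$\exp\Big(-\frac\Gamma2\sum_x|\psi_x|^2+b\sum_{(x,y)}\psi_x\cdot\psi_y+\Gamma\sum_x\psi_x\cdot w_x\Big).$$
Let $\mathcal A$ be the adjacency matrix. Integrating over $\psi$ gives a clock ferromagnet with coupling matrix $\Gamma^2(\Gamma-b\mathcal A)^{-1}$ for the $w_x$. Its entries dominate those of $\Gamma+b\mathcal A$, so its correlations dominate those of (13).

Summing instead over the spins gives $\exp(b\sum\psi_x\cdot\psi_y)\prod_x\nu(d\psi_x)$. Given $\psi$, the spins are independent, and the mean of a spin in block $x$ is an observable of unit charge in the angle $\arg\psi_x$.

Split $\nu=\nu_0+\nu_1$. The density of $\nu_0$ is the minimum over the angle of that of $\nu$ when $||\psi|-1|\le\delta'$, and zero otherwise. Mark the blocks where $\nu_1$ is selected. The model is reflection positive through bonds, and its partition function is at least 1 by Jensen's inequality. The chessboard estimate [20] therefore bounds the probability that $m$ given blocks are marked by
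$$\Big(\int e^{2b|\psi|^2}d\nu_1\Big)^m.$$
This integral tends to zero by (14) and (15).

Let $\xi$ consist of the marks and the moduli $|\psi_x|$. An edge between unmarked blocks has coupling $b|\psi_x||\psi_y|$, which is within $\delta$ of $b$ for small $\delta'$. On the other edges take $J_e=b$, and include the remaining factor in the defect of a marked endpoint, together with the density of $\nu_1$. For large $N$, the Proposition gives the upper bound at $\beta=1$, and hence for all $\beta\le1$.

*Lower bound.* Replacing the clock spins by continuous ones lowers $G_r$. Let $\tilde\nu$ be the law of $w$ in a single block of continuous spins with the weight $e^{\Gamma|w|^2/2}$. It is rotation invariant. Adding to $w$ a Gaussian vector of covariance $1/\Gamma$ gives the law $\nu$, so $|w|\to1$ in probability.

Choose $a'<a<1$ with $ba'^2>\beta_c$. For large $N$, the probability $p=\tilde\nu(|w|>a)$ satisfies
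$$p(a-a')>(1-p)e^{16b}.\tag{16}$$
Given the moduli $\varrho_x=|w_x|$ in a finite box, the angles form an XY model with couplings $b\varrho_x\varrho_y$. Its partition function $Y(\varrho)$ and its correlation $g(\varrho)$ between $0$ and $x$ increase with $\varrho$. Harris' inequality for independent moduli gives
$$\langle w_0\cdot w_x\rangle=\frac{\mathbb E[\varrho_0\varrho_x\,gY]}{\mathbb E[Y]}\ge\mathbb E[\varrho_0\varrho_x\,g]\ge a^2\,\mathbb E[g(\varrho')].$$
Here the $\varrho'_y$ are independent, equal to $a$ with probability $p$ and to $0$ otherwise.

It remains to remove the dilution at a small cost in the coupling; diluted XY models are treated by another method in [21]. Vary one modulus $t$, keeping all moduli in $[0,1]$. By (3), $Y^2\partial_tg$ is a power series in $t$ with non-negative coefficients. Since $Y$ varies by at most a factor $e^{4b}$, we have $g'(t)\ge e^{-8b}g'(t')$ for $t\ge t'$. With (16),
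$$p\,[g(a)-g(a')]\ge(1-p)e^{8b}g'(a')\ge(1-p)[g(a')-g(0)].$$
The random moduli can thus be replaced one at a time by $a'$ without increasing the average. The result is an XY correlation at coupling $ba'^2>\beta_c$. As $\langle w_0\cdot w_{re_1}\rangle=(N\mu/\Gamma)^2G_r$, the lower bound follows from (II).

For fixed $N$, both (16) and $ba'^2>\beta_c$ are strict inequalities. They persist when all couplings are multiplied by $\beta$ slightly smaller than 1. ∎

### 3.3. Magnetization of the nearest-neighbour model

The nearest-neighbour model has no small parameter, and a different argument is needed.

**Theorem 3.** *For model (1) with unit nearest-neighbour couplings, the spontaneous magnetization vanishes and $c/|x|\le G(x)\to0$ whenever*
$$2.1\le\beta\le\frac{\ln2}{4\sin^2(\pi/q)}.\tag{17}$$
*The right side exceeds $2.18$ for every $q\ge11$.*

The idea of two reflection clusters that block each other is due to Lammers [22]. It was transferred to the square lattice in [9,14], and used with three-site links for Lipschitz heights in [23]. The conditioning in the last step follows Glazman, Harel and Zelesko [24].

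*Proof.* View the triangular lattice as the union of the edge-disjoint triangles $\{v,v+e_1,v+e_2\}$, $v\in\mathbb Z^2$. Two triangles are adjacent if they share a site, so they again form a triangular lattice. Two models are considered on it:

- integer heights with edge weights $I_{k-k'}(\beta)$, and the reflection $k\to1-k$;
- the clock model with coupling $\beta$, and the reflection $\theta\to2\pi/q-\theta$.

A site is *low* if its value lies strictly on the same side of the mirror as $0$.

*Links.* Reflecting the sites of a triangle separately produces four weights: $W$ when all three are on the same side, and $W_i$ when site $i$ is alone on its side. With $w=\min_iW_i$, the weight of the triangle equals
$$w+\sum_i(W_i-w)\,\mathbf 1[\text{the two sites other than }i\text{ are on one side}]+\Big(W+2w-\sum_iW_i\Big)\mathbf 1[\text{all are on one side}].$$
The last coefficient is non-negative. Indeed, $W_1=Wt_{12}t_{13}$ and so on, with $t_{ij}\in[0,1]$, and if $w=W_3$ the coefficient is at least $W(1-t_{13})(1-t_{23})$.

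Selecting one term in each triangle links none, two or three of its sites. Sites on the mirror are never linked. Reflecting a linked cluster preserves the weight.

Let $\rho^+$ be the conditional probability that a triangle links no low sites. It equals 1 if at most one site is low. Otherwise it is $w$ divided by the current weight. Let $\rho^-$ be the same quantity for the opposite configuration, obtained by $k\to-k$ or $\theta\to-\theta$. We claim that (17) implies
$$\rho^++\rho^-\ge1.\tag{18}$$

For heights, only the triples $(-j,0,k)$ with $j,k\ge0$ need to be checked. We use the fact that $I_j$ decreases with $j\ge0$, and the inequalities $\frac j{j+1}I_j^2\le I_{j-1}I_{j+1}\le I_j^2$ [25].

- If $j=k=0$, then $\rho^\pm=(I_1/I_0)^2>1/2$, because $I_1/I_0$ increases with $\beta$ and exceeds $0.713$ at $\beta=2.1$.
- If $k\ge1$, the bound $I_{j+k}/I_{j+1-k}\le I_{j+k}/I_{j+k-1}\le I_k/I_{k-1}$ shows that $w$ is attained when $-j$ or $k$ is alone. Hence
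$$\rho^+=\min(1,y^+),\qquad y^+=\frac{I_{j+1}I_{k-1}}{I_jI_k}.$$
For $j=0$ this gives $\rho^+=1$, and symmetrically $\rho^-=1$ when $k=0<j$. For $j,k\ge1$, the corresponding quantity $y^-$ satisfies $y^+y^-\ge1/4$, so $y^++y^-\ge1$.

For the clock model, put $s_i=\sin(\pi/q-\theta_i)$ and $s_*=\sin(\pi/q)$. Reflections only change the signs of the $s_i$, and the weight is proportional to $e^{\beta(s_1s_2+s_2s_3+s_3s_1)}$. Its minimum is attained when the site with the largest $|s_i|$ is alone. Every non-zero $|s_i|$ is at least $s_*$. Three cases need to be checked.

- For $(0,0,0)$, $\rho^\pm=e^{-4\beta s_*^2}\ge1/2$.
- For $(0,0,\phi)$ with $0<\phi\le\pi$, $\rho^+=1$. For the opposite triple, $\rho^-=1$.
- For $(-\phi',0,\phi)$ with $0<\phi,\phi'<\pi-\pi/q$, we have $\rho^+=\min(1,y^+)$ with
$$y^+=e^{-2\beta s_*[\sin(\phi'+\pi/q)-\sin(\phi-\pi/q)]}.$$
Then $y^+y^-=e^{-4\beta s_*^2(\cos\phi+\cos\phi')}\ge1/4$.

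This proves (18). Given the configuration, colour the triangles independently, $+$ with probability $(1+\rho^+-\rho^-)/2$ and $-$ otherwise. By (18), this probability is at most $\rho^+$. Colours and links can therefore be coupled so that *low sites are linked only in $-$ triangles*.

*Slow decay.* Take the height model on the triangles $v\in\{0,\dots,n\}^2$, with height $0$ on the sites shared with other triangles. Exactly one of two events occurs: a $+$ path joins bottom to top, or a $-$ path joins left to right. By symmetry, each has probability $1/2$.

The ends of a $+$ crossing divide the boundary into two arcs that are not linked. Reflecting the clusters of one arc changes its boundary height to 1. The probability of a crossing with given ends is therefore at most the ratio of the partition functions with boundary heights $(0,1)$ and $(0,0)$.

By Fourier duality, this ratio is at most the correlation between the two ends in the XY model on the honeycomb lattice. Contracting one family of honeycomb edges increases it and gives the square lattice. A sum of $(n+1)^2$ values of $G_{XY}$ at distances of order $n$ is thus at least $1/2$. By (I),
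$$\beta_c\le2.1,\tag{19}$$
and so $G(x)\ge G_{XY}(x)\ge c/|x|$.

*Absence of order.* Adding diagonal couplings increases correlations, so it suffices to treat the triangular lattice. The infinite-volume state with boundary angle $0$ is translation invariant and extremal [26]. Suppose that its magnetization is positive. In finite volume, only clusters linked to the boundary contribute to $\langle\sin(\pi/q-\theta_0)\rangle=s_*\langle\cos\theta_0\rangle$. Hence an infinite $-$ cluster exists with positive probability, and almost surely by ergodicity.

Changing an angle $\phi\in(0,\pi)$ into $-\phi$ cannot increase $\rho^+$. If the other two sites are not both low, then $\rho^+=1$ before the change. If they are, then $\rho^+\ge e^{-2\beta s_1s_2}$ before and $\rho^+\le e^{-2\beta s_1s_2}$ after. The colours can thus be realized as increasing functions of the signs of the angles and of independent uniform variables. This has two consequences.

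1. Making all signs in a box negative destroys no $-$ triangle, and leaves each triangle of the box a probability at least $1/2$ of being $-$. The whole box can therefore be coloured $-$ at a finite cost. The Burton-Keane argument [27] shows that there is at most one infinite $-$ cluster, and likewise for $+$.
2. In finite volume, given all the $|\theta_i|$, the signs form an Ising ferromagnet in zero field. The conditional colouring is positively associated and symmetric under exchange of the colours.

Choose boxes $\Lambda\subset\Lambda'$ such that the following event has probability above $1-10^{-4}$: a $-$ path joins $\Lambda$ to $\partial\Lambda'$, and for each colour all paths from $\Lambda$ to $\partial\Lambda'$ are connected inside $\Lambda'$. This event is local. The same bound therefore holds in a large finite volume, conditionally on some value of the $|\theta_i|$, which we now fix.

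For an arc $I$ of $\partial\Lambda'$, let $e^{-f(I)}$ be the probability that no $-$ path joins $\Lambda$ to $I$ inside $\Lambda'$. Positive association makes $f$ subadditive. A single triangle has $f\le\ln2$, and the whole boundary has $f\ge\ln10^4$. We can thus cut off three consecutive arcs with $\ln5\le f\le\ln10$, and the remaining arc has $f\ge\ln10$.

By colour symmetry, with probability at least $1/5-10^{-4}$ a $-$ path joins the first arc to the third while a $+$ path joins the second to the fourth. This is impossible in the plane. The magnetization therefore vanishes. Correlations in the extremal state then tend to zero, and they dominate $G$. ∎

## 4. Conclusions

The critical phase of five-state clock spins, previously supported by perturbative and numerical calculations, has been proved to exist for a finite-range ferromagnet with the cosine interaction. Five is the smallest number of states for which this happens in that family. For weak anisotropy on the square lattice, algebraic decay was shown to persist whenever the XY helicity modulus lies below $q^2T/8\pi$, the value tested in [5].

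The preprint [12] enters only through (4) and the exponent $1/4$. For $q\ge8$, the existence of the critical phases in Theorems 1 and 2 does not depend on it, since $\kappa_1(\beta)=\beta$ and (19) gives $\beta_c<q^2/8\pi$.

For the nearest-neighbour clock model, two distinct transitions were obtained for all $q\ge11$. The range $5\le q\le10$, the onset of order beyond the value $q^2T/8\pi$, and the essential singularities at the two transitions are not established here.
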